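\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}{Lemma}[theorem]
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\KP}{\mathrm{KP}}
\newcommand{\ATR}{\mathrm{ATR}_0}
\newcommand{\CA}[1]{\Pi^1_{#1}\text{-}\mathrm{CA}_0}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\zs}{0^{\sharp}}
\newcommand{\forces}{\Vdash}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Pt}{\operatorname{Point}}
\newcommand{\concat}{{}^\smallfrown}

\title[Analytic determinacy and zero sharp]{Analytic determinacy and zero sharp in second-order arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

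\begin{abstract}
Harrington's theorem, that lightface analytic determinacy implies the existence of $\zs$, is provable in second-order arithmetic, and indeed in its fragment $\CA3$. Earlier proofs pass through Harrington's principle, which by results of Cheng and Schindler yields $\zs$ in fourth-order arithmetic, but not in second-order or third-order arithmetic. We use instead a truth-telling game for the constructible universe. When enough time remains on the opponent's count-down clocks, the verdicts of a winning strategy become independent of the play, and from them we define both a truth predicate and a closed unbounded class of indiscernibles for $L$. It follows that analytic determinacy, analytic Turing determinacy and the existence of $\zs$ are equivalent over $\CA3$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The theorem of Martin~\cite{Martin70} and Harrington~\cite{Harrington}, that analytic determinacy is equivalent to the existence of sharps, is the prototype for the many known equivalences between determinacy and large cardinals. Its lightface form relates two assertions about real numbers, and so one would expect it to have a proof that speaks only of real numbers. Harrington's half of the theorem, however, has so far required uncountable cardinals. This article gives a proof in second-order arithmetic $\Z_2$.

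Our games have two players, who alternately choose natural numbers for $\omega$ many rounds. By \emph{$\Sigma^1_1$-determinacy} we mean that such a game is determined whenever the winning condition for one of the players is $\Sigma^1_1$, without real parameters. By \emph{$\Sigma^1_1$ Turing determinacy} we mean that every such $\Sigma^1_1$ set of reals that is closed under Turing equivalence contains or is disjoint from a cone $\{y\mid y\geq_T\tau\}$.

We say that \emph{$\zs$ exists} if there is a complete consistent extension of $\ZFC+V{=}L$, in the language with constants $d_0,d_1,\ldots$, which asserts that these are increasing order-indiscernible ordinals and which has the following properties. Here $t$ ranges over the definable Skolem terms.
\begin{itemize}
\item It is \emph{unbounded}: it asserts that $t(d_0,\ldots,d_{k-1})$, if an ordinal, is below $d_k$.
\item It is \emph{remarkable}: it asserts that if $t(d_0,\ldots,d_{j+k})<d_j$, then this value equals $t(d_0,\ldots,d_{j-1},d_{j+k+1},\ldots,d_{j+2k+1})$.
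\item It is \emph{well-founded}: for every countable well-order, the model generated by indiscernibles of that order type is well-founded.
\end{itemize}
This is the usual definition by an Ehrenfeucht--Mostowski blueprint~\cite[\S9]{Kanamori}, and it is a $\Sigma^1_3$ sentence. One may alternatively define $\zs$ as a countable iterable mouse; the standard translation between the definitions involves only countable structures.

The classical proof of Harrington's theorem has two steps. First, determinacy implies \emph{Harrington's principle}, that there is a real $\tau$ for which every $\tau$-admissible ordinal is a cardinal of $L$. Second, by an argument of Silver, one collapses a suitable uncountable elementary substructure of a level of $L[\tau]$ and obtains a nontrivial elementary embedding of $L$. The first step can be carried out in $\Z_2$. Cheng and Schindler~\cite{ChengSchindler} proved that the second cannot, and not even in third-order arithmetic $\Z_3$. This leaves the following question, for which see Cheng's monograph~\cite{Cheng}.

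\begin{question}\label{Q}
Does $\Z_2$ prove that $\Sigma^1_1$-determinacy implies the existence of $\zs$?
\end{question}

\noindent To our knowledge the question has been open even for $\Z_3$. The answer is yes, and a single game suffices.

\begin{maintheorem*}
The following are equivalent over $\CA3$, and hence over $\Z_2$.
\begin{enumerate}
\item $\Sigma^1_1$-determinacy.
\item $\Sigma^1_1$ Turing determinacy.
\item The truth-telling game for $L$, defined in section~\ref{S.game}, is determined.
\item $\zs$ exists.
\end{enumerate}
\end{maintheorem*}

The proof is divided among theorems~\ref{T.oracle}, \ref{T.indiscernibles}, \ref{T.sharp} and~\ref{T.Martin}. The new content is in theorem~\ref{T.indiscernibles}, which produces indiscernibles directly, without first constructing an elementary embedding of $L$.

\section{The surrounding work}

The guiding idea comes from Gitman and Hamkins~\cite{GitmanHamkins}. In their truth-telling game, an interrogator asks about truth in the set-theoretic universe while counting down in the ordinals, and a truth-teller must answer coherently. They show that the interrogator has no winning strategy. They then show that the answers of a winning strategy for the truth-teller do not depend on the play, provided that enough time remains on the clock, and so these answers form a truth predicate. The method has since been used to calibrate the class forcing theorem~\cite{GHHSW} and has been carried over to weak set theories~\cite{FrittaionGenovesi}. We follow the same plan for $L$. Our players can name only integers, so the interrogator will play a well-founded tree, and the clock readings will be the ranks of its nodes, which the truth-teller does not see.

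The best previous results on question~\ref{Q} are those of Cheng and Schindler~\cite{ChengSchindler}. They proved that $\Z_2$ with Harrington's principle is equiconsistent with $\ZFC$, that $\Z_3$ with Harrington's principle is equiconsistent with $\ZFC$ plus a remarkable cardinal, and that in $\Z_4$ the principle implies that $\zs$ exists. Thus Harrington's theorem was known in $\Z_4$. The boldface theorem, in which one assumes determinacy relative to every real parameter, was known in $\Z_2$; see~\cite{Cheng}. That hypothesis can be applied again to the winning strategy it has just supplied, which the lightface hypothesis does not permit.

Several of our tools are classical. The game of section~\ref{S.game} is a boundedness game in the manner of Solovay, and the set of degrees used there is a variant of the one used by Harrington~\cite{Harrington}, following H.~Friedman. The tagged trees of section~\ref{S.clocks} and the retagging lemma are due to Steel~\cite{Steel}. Harrington used them to show that the constructible subsets of an ordinal $\gamma$ appear in $L[\tau]$ shortly after stage $\gamma$, and Sami~\cite{Sami} later found a forcing-free route to Harrington's principle. The category argument in lemma~\ref{L.independent} is a form of Harrington's argument.

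What we add is the use of information that Harrington's principle discards. The verdicts about $L_\gamma$ are given by a $\Delta_1$ definition with parameters strictly below $\gamma$. Moreover, the assertion that the truth-teller has named $\gamma$ itself is a $\Pi_2$ property of the ordinals below $\gamma$, uniformly in $\gamma$ (lemma~\ref{L.pointer}). Consequently $\Sigma_2$ reflection, which second-order arithmetic can supply, is able to do the work formerly done by uncountable cardinals.

\section{A truth-telling game for $L$}\label{S.game}

We speak of sets in second-order arithmetic by coding them with well-founded trees, as in~\cite[\S VII.3]{Simpson}. Over $\ATR$ this gives a universe $V$ in which every set is countable and every well-founded relation has a collapse. For $k\geq1$, the $\Sigma_k$ formulas of set theory correspond to the $\Sigma^1_{k+1}$ formulas of arithmetic. The present section needs only $\CA1$.

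A \emph{tree} is a nonempty subset of $\omega^{<\omega}$ closed under initial segments, and $|x|$ is the rank of the root of a well-founded tree $x$. Consider the language with $\in$ and constants $c_m$ for $m\in\omega$. A \emph{diagram} is the function assigning to each sentence of this language its truth value, $0$ or $1$, in some extensional structure $M=\langle\omega,E\rangle$, where $c_m$ denotes $m$.

By recursion on a set $a$, say that $m$ \emph{represents} $a$ in $M$ if every $k\mathrel{E}m$ represents an element of $a$, and every element of $a$ is represented by some $k\mathrel{E}m$. A number represents at most one set, and by extensionality a set has at most one representative. If $n$ represents a transitive set $A$, then the $E$-predecessors of $n$ form a copy of $\langle A,\in\rangle$. Writing $\varphi^n$ for the relativization of a set-theoretic formula $\varphi$ to $c_n$, we therefore have
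\begin{equation}\label{E.relativize}
M\models\varphi^n(c_{m_1},\ldots,c_{m_k})\quad\text{if and only if}\quad A\models\varphi(a_1,\ldots,a_k),
\end{equation}
whenever each $m_i$ represents $a_i\in A$.

The \emph{truth-telling game for $L$} is played as follows. In round $i$, the interrogator declares whether the $i$th finite sequence belongs to a set $x\subseteq\omega^{<\omega}$, and the truth-teller gives a verdict, $0$ or $1$, on the $i$th sentence. She wins if $x$ is not a well-founded tree, or if her verdicts form the diagram of a structure in which $L_{|x|}$ is represented.

Her winning condition is $\Sigma^1_1$. Indeed, for a well-founded tree $x$, the set $L_{|x|}$ is represented in $M$ exactly when there are a countable $\omega$-model $K$ of Kripke--Platek set theory $\KP$, containing $x$ and assigning it some rank $\alpha$, and an isomorphism of $(L_\alpha\cup\{L_\alpha\})^K$ with an $E$-downward closed part of $M$. The point is that $\alpha$ must lie in the well-founded part of $K$, where ranks and levels of $L$ are computed correctly.

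\begin{definition}
A real $\tau$ is an \emph{$L$-oracle} if for every well-founded tree $x$, the real $\tau\oplus x$ computes the diagram of a structure in which $L_{|x|}$ is represented.
\end{definition}

\noindent By the preceding paragraph, this is a $\Pi^1_2$ property of $\tau$.

\begin{theorem}\label{T.oracle}
In $\CA1$, each of statements {\rm(1)}, {\rm(2)} and {\rm(3)} of the main theorem implies that there is an $L$-oracle.
\end{theorem}

\begin{proof}
Statement (1) implies (3), since the game is $\Sigma^1_1$. Assume (3), and suppose that the interrogator has a winning strategy. The trees it produces form a boldface $\Sigma^1_1$ collection of well-founded trees, and so by the boundedness theorem their ranks lie below a countable ordinal $\beta$. The truth-teller then defeats the strategy by reciting the diagram of a copy of $L_{\beta+\omega}$. So it is the truth-teller who has a winning strategy, and any such strategy is an $L$-oracle.

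Now assume (2). Let $\mathcal A$ consist of the reals $y$ such that for every well-founded tree $x\leq_Ty$, there is a diagram computable from $y$ in whose structure $L_{|x|}$ is represented. This set is $\Sigma^1_1$ and closed under Turing equivalence. It also meets every cone. Given $z$, the Gandy basis theorem (a nonempty $\Sigma^1_1(z)$ set has a member $D$ with $\omega_1^{D\oplus z}=\omega_1^z$; see~\cite{Sacks}) provides the diagram $D$ of an $\omega$-model of $\KP$ containing $z$, with $\omega_1^{D\oplus z}=\omega_1^z$. The well-founded part of this model is admissible and contains $z$, and so it contains $L_\alpha$ for every $\alpha<\omega_1^z$. Hence $D\oplus z\in\mathcal A$. By (2), the set $\mathcal A$ contains the cone above some $\tau$. Since $\tau\oplus x\in\mathcal A$ for every $x$, the real $\tau$ is an $L$-oracle.
\end{proof}

\section{Count-down clocks}\label{S.clocks}

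In this section and the next we work in the theory $T$, which is $\CA3$ together with the assertion that every real belongs to a countable coded $\beta_3$-model, that is, an $\omega$-model correct for $\Sigma^1_3$ statements. The extra axiom will be removed by the following known result.

\begin{theorem}[{see \cite[\S\S VII.6--7]{Simpson}}]\label{T.conservation}
The theory $T$ is equivalent to strong $\Sigma^1_3$ dependent choice, and every $\Pi^1_4$ sentence provable in $T$ is provable in $\CA3$.
\end{theorem}

The sets coded in a $\beta_3$-model form a transitive set $N\prec_{\Sigma_2}V$. So $T$ proves that every set belongs to such an $N$. This gives $\Sigma_2$-separation and $\Sigma_1$-collection, and with them $\Sigma_2$ induction, $\Sigma_1$ recursion, and the closure of the $\Delta_1$ relations under bounded quantification. Every such $N$ is admissible and contains $\omega$.

Ordinal products have their usual meaning, so that $2\gamma=\gamma$ for limit $\gamma$. Call $\gamma>0$ \emph{round} if $\omega\gamma=\gamma$. Round ordinals are limits, a limit of round ordinals is round, and the height of every transitive $N\prec_{\Sigma_2}V$ is round.

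A \emph{condition} is a function $p$ from a finite tree to $\Ord\cup\{\infty\}$ such that $p(s\concat i)<p(s)$ whenever $s\concat i\in\dom p$. Here $\infty$ is above all ordinals, and by convention $\infty<\infty$. The values of $p$ are its \emph{tags}. One should think of $p$ as part of the interrogator's tree, with each node showing the time left on its clock. We write $q\leq p$, and call $q$ an \emph{extension} of $p$, if $q\supseteq p$.

Let $p\equiv_\xi q$ mean that $p$ and $q$ have the same domain, and that at every node their tags are equal or are both at least $\omega\xi$. A property of conditions is \emph{$\xi$-invariant} if it respects $\equiv_\xi$. It is then also $\zeta$-invariant for all $\zeta\geq\xi$.

\begin{lemma}[Steel]\label{L.retag}
If $p\equiv_{\xi+1}q$ and $p'\leq p$, then there is $q'\leq q$ with $q'\equiv_\xi p'$, all of whose new tags are ordinals below $\omega(\xi+1)$.

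Consequently, if $\Theta$ is $\xi$-invariant, then the properties ``some extension of $p$ satisfies $\Theta$'' and ``every extension of $p$ satisfies $\Theta$'' are $(\xi+1)$-invariant, and in both it suffices to consider extensions whose new tags are below $\omega(\xi+1)$.
\end{lemma}

\begin{proof}
Let $B=\{s\in\dom p'\mid p'(s)\geq\omega\xi\}$. This finite set is closed under initial segments. Let $h(s)$ be the rank of $s$ in $B$, so that $p'(s)\geq\omega\xi+h(s)$ for $s\in B$. Extend $q$ to $\dom p'$ by giving a new node $s$ the tag $\omega\xi+h(s)$ if $s\in B$, and the tag $p'(s)$ otherwise. Since $p\equiv_{\xi+1}q$, the resulting function $q'$ agrees with $p'$ outside $B$ and satisfies $q'(s)\geq\omega\xi+h(s)$ throughout $B$, including at the old nodes. Thus every new node has a smaller tag than its parent, and $q'\equiv_\xi p'$. The invariance claims follow at once, and the bound on new tags follows by taking $q=p$.
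\end{proof}

Fix a real $\tau$ and an oracle program $e$. The notions defined below depend on both, and $\tau$ is allowed as a parameter in all complexity calculations. A condition $p$ answers the query ``is $s\in x$?'' positively if $s\in\dom p$, and negatively if $s$ properly extends a node with tag $0$. Say that $p$ \emph{gives verdict} $v\in\{0,1\}$ on a sentence $\sigma$ if program $e$, on input $\sigma$ with oracle $\tau\oplus x$, halts with output $v$ using only answers about $x$ supplied by $p$. If the verdict is $1$, then $p$ \emph{affirms} $\sigma$. These properties are $\Delta_1$ and $1$-invariant, and they pass to extensions.

We next say when a condition commits the truth-teller to using $m$ as her name for the ordinal $\xi$. Define $p\forces m\approx\xi$ to hold if for every $p'\leq p$,
\begin{enumerate}
\item[(i)] for every $\eta<\xi$, there are $p''\leq p'$ and $k$ such that $p''$ affirms $c_k\in c_m$ and $p''\forces k\approx\eta$; and
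\item[(ii)] for every $k$ such that $p'$ affirms $c_k\in c_m$, there are $p''\leq p'$ and $\eta<\xi$ such that $p''\forces k\approx\eta$.
\end{enumerate}
Each stage of this recursion is a proper class, and so it needs justification.

\begin{lemma}\label{L.forcing}
There is a $\Delta_1$ relation $\forces$ satisfying this recursion. The property $p\forces m\approx\xi$ is $(2\xi+3)$-invariant and passes to extensions of $p$.
\end{lemma}

\begin{proof}
A $\zeta$-invariant property is determined by its restriction to the set of conditions with tags in $\omega\zeta\cup\{\infty\}$, since larger tags may be replaced by $\infty$. Suppose that for each $\eta<\xi$ we have a $(2\eta+3)$-invariant relation, specified in this way by a set. Since $2\eta+3\leq2\xi+1$, the requirements on $p''$ in (i) and (ii) are $(2\xi+1)$-invariant. By two applications of lemma~\ref{L.retag}, the resulting property of $p$ is $(2\xi+3)$-invariant, and its quantifiers over conditions may be restricted to extensions whose new tags are below $\omega(2\xi+3)$. So the set specifying stage $\xi$ is obtained from the earlier sets by a $\Delta_1$ operation, and $\Sigma_1$ recursion applies. Persistence under extension is clear from the form of the definition.
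\end{proof}

The main observation of this section concerns the case where $\xi$ is round. A \emph{template} is defined just like a condition, except that it may also use formal tags $*+\nu$ for $\nu<\omega3$. These are ordered according to $\nu$, above all ordinals and below $\infty$. A template $\pi$ is \emph{below} $\gamma$ if all its ordinal tags are less than $\gamma$. In that case, let $\pi[\gamma]$ be the condition obtained by replacing each $*+\nu$ by $\gamma+\nu$. Let $\pi[\infty]$ be the condition obtained by replacing each $*+\nu$ by $\infty$. For round $\gamma$ we have
\begin{equation}\label{E.template}
\pi[\gamma]\equiv_\gamma\pi[\infty].
\end{equation}

For $\pi$ below $\gamma$, let $\Pt_\gamma(\pi,m)$ assert that for every template $\pi'\supseteq\pi$ below $\gamma$,
\begin{enumerate}
\item[(i$'$)] for every $\eta<\gamma$, there are a template $\pi''\supseteq\pi'$ below $\gamma$ and a number $k$ such that $\pi''[\infty]$ affirms $c_k\in c_m$ and $\pi''[\infty]\forces k\approx\eta$; and
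\item[(ii$'$)] for every $k$ such that $\pi'[\infty]$ affirms $c_k\in c_m$, there are a template $\pi''\supseteq\pi'$ below $\gamma$ and $\eta<\gamma$ such that $\pi''[\infty]\forces k\approx\eta$.
\end{enumerate}
Notice that $\gamma$ occurs here only as a bound on the quantifiers.

\begin{lemma}\label{L.pointer}
Let $\pi$ be a template and $m\in\omega$.
\begin{enumerate}
\item If $\gamma$ is round and $\pi$ is below $\gamma$, then $\pi[\gamma]\forces m\approx\gamma$ if and only if $\Pt_\gamma(\pi,m)$.
\item The class of $\gamma$ with $\Pt_\gamma(\pi,m)$ is closed under limits.
\item The truth value of $\Pt_\gamma(\pi,m)$ is the same for all $\gamma$ that are heights of transitive sets $N\prec_{\Sigma_2}V$ containing $\tau$ and $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we have $\omega(2\gamma+3)=\gamma+\omega3$. By the proof of lemma~\ref{L.forcing}, each quantifier over extensions in the definition of $\pi[\gamma]\forces m\approx\gamma$ may be restricted to any collection of extensions that includes all those with new tags below $\gamma+\omega3$. We may therefore let $p'$ and $p''$ range over the conditions $\pi'[\gamma]$ and $\pi''[\gamma]$, for templates $\pi''\supseteq\pi'\supseteq\pi$ below $\gamma$. Affirmation is $\gamma$-invariant, and so is forcing $k\approx\eta$ for $\eta<\gamma$. By~\eqref{E.template} we may replace these conditions by $\pi'[\infty]$ and $\pi''[\infty]$, which turns (i) and (ii) into (i$'$) and (ii$'$).

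Statement (2) holds because templates are finite. An instance of (i$'$) or (ii$'$) at a limit of members of the class is already an instance at one of those members, and the witness found there still works.

For (3), delete the bound $\gamma$ from all the quantifiers. The result is a $\Pi_2$ assertion about $\pi$, $m$ and $\tau$. If $N$ is as stated and has height $\gamma$, then the templates in $N$ are exactly those below $\gamma$, and our $\Delta_1$ relations are absolute to $N$. So $\Pt_\gamma(\pi,m)$ holds exactly when this $\Pi_2$ assertion is true in $N$, and hence exactly when it is true in $V$.
\end{proof}

\section{From verdicts to indiscernibles}\label{S.indiscernibles}

We can now extract indiscernibles from an $L$-oracle. By lemma~\ref{L.pointer}, one and the same finite play can commit the truth-teller to naming many different ordinals $\gamma$ by $m$, according to how the hidden clocks are set. If her verdicts are independent of the play, then she must say the same things about all these ordinals. We write $\vec\xi<\gamma$ to mean that every entry of the tuple $\vec\xi$ is an ordinal below $\gamma$.

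\begin{theorem}\label{T.indiscernibles}
Assume $T$, and suppose that there is an $L$-oracle. Then there is a closed unbounded class $C$ of admissible ordinals above $\omega$, which is $\Delta_1$-definable from parameters, such that:
\begin{enumerate}
\item $L_\gamma\prec L_\delta$ whenever $\gamma<\delta$ are in $C$.
\item If $\vec\gamma$ and $\vec\gamma\,'$ are increasing tuples of the same length from $C\cap\delta$, where $\delta\in C$, and the ordinals $\vec\xi$ lie below all entries of both, then for every formula $\varphi$,
$$L_\delta\models\varphi(\vec\xi,\vec\gamma)\leftrightarrow\varphi(\vec\xi,\vec\gamma\,').$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\tau$ be an $L$-oracle. Fix a transitive $N\prec_{\Sigma_2}V$ containing $\tau$, and let $\theta$ be its height. Thus $\theta$ is a countable round ordinal.

Suppose that a program $e$ has been chosen, and let $\psi(u_1,\ldots,u_k)$ be a formula, possibly containing constants. Say that a condition $q$ \emph{allows} verdict $v$ for $\psi(\xi_1,\ldots,\xi_k)$ if there are $r\leq q$ and numbers $m_1,\ldots,m_k$ such that $r\forces m_i\approx\xi_i$ for each $i$ and $r$ gives verdict $v$ on $\psi(c_{m_1},\ldots,c_{m_k})$. By lemmas~\ref{L.retag} and~\ref{L.forcing}, this relation is $\Delta_1$, and it is $(2\xi+4)$-invariant in $q$ whenever all $\xi_i\leq\xi$. In particular, it is $\gamma$-invariant if $\gamma$ is round and $\vec\xi<\gamma$. Say that $q$ \emph{settles} $\psi$ if for every tuple $\vec\xi$ of ordinals it allows exactly one verdict for $\psi(\vec\xi)$. We then denote this verdict by $\|\psi(\vec\xi)\|_q$.

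\begin{sublemma}\label{L.independent}
There are a program $e$, a number $n$ and a condition $q_0\in N$ such that:
\begin{enumerate}
\item[(a)] every $q\leq q_0$ allows some verdict for $\psi(\vec\xi)$, for every $\psi$ and all ordinals $\vec\xi$;
\item[(b)] $q_0$ settles $\varphi^n$, for every formula $\varphi$ of set theory;
\item[(c)] if $\vec\xi<\theta$, then $\|\varphi^n(\vec\xi)\|_{q_0}$ is the truth value of $\varphi(\vec\xi)$ in $L_\theta$.
\end{enumerate}
\end{sublemma}

\begin{proof}
Let $\mathcal G$ be the space of all functions $G$ from a tree $x_G$ to $\theta+1$ with the following properties: the root has tag $\theta$; nodes with tag $0$ are terminal; and if $G(s)>0$, then every $s\concat i$ is in $x_G$, and the tags of these nodes are exactly the ordinals below $G(s)$. Each $x_G$ is well-founded of rank $\theta$, and each query about $x_G$ is answered by some condition contained in $G$. Regarded as a $G_\delta$ subset of a countable product of countable discrete spaces, $\mathcal G$ is Polish. A base is given by the sets $[r]=\{G\mid r\subseteq G\}$, for conditions $r$ with root tag $\theta$, and these are nonempty because $\theta$ is countable.

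Let $B_{e,n}$ be the set of $G$ for which program $e$ with oracle $\tau\oplus x_G$ computes the diagram of a structure $M_G$ in which $n$ represents $L_\theta$. This set is Borel, by the recursive definition of representation. Since $\tau$ is an $L$-oracle, these countably many sets cover $\mathcal G$. So we may fix $e$, $n$ and a condition $p$ with root tag $\theta$ such that $B_{e,n}$ is comeager in $[p]$.

We claim that for $r\leq p$ and $\xi<\theta$,
\begin{equation}\label{E.truth}
r\forces m\approx\xi\quad\text{if and only if}\quad
m\text{ represents }\xi\text{ in }M_G\text{ for comeager many }G\in[r].
\end{equation}
Assume this for all $\eta<\xi$. Since Borel sets have the Baire property, comeager many $G\in[p]$ have the feature that, for all $k$ and all $\eta<\xi$, the number $k$ represents $\eta$ in $M_G$ exactly when some condition contained in $G$ forces $k\approx\eta$. Also, for $G\in B_{e,n}$, we have $k\mathrel{E}m$ in $M_G$ exactly when some condition contained in $G$ affirms $c_k\in c_m$. An open set is comeager in another open set exactly when it is dense there. So clause (i), taken over all extensions of $r$, says that for comeager many $G\in[r]$, every $\eta<\xi$ is represented by an $E$-predecessor of $m$. Likewise clause (ii) says that for comeager many $G\in[r]$, every $E$-predecessor of $m$ represents some $\eta<\xi$. This proves~\eqref{E.truth} by induction.

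Now let $\vec\xi<\theta$ and $q\leq p$. For comeager many $G\in[q]$, each $\xi_i$ has a representative $m_i$ in $M_G$, and by~\eqref{E.truth} this is forced by a condition contained in $G$. A large enough finite part of such a $G$ also gives a verdict on $\psi(c_{m_1},\ldots,c_{m_k})$. So every extension of $p$ allows some verdict for $\psi(\vec\xi)$. Next, suppose that $r\leq p$ witnesses that $p$ allows $v$ for $\varphi^n(\vec\xi)$, using the numbers $m_i$. By~\eqref{E.truth}, there is $G\in[r]\cap B_{e,n}$ for which each $m_i$ represents $\xi_i$. By~\eqref{E.relativize}, the verdict $v$ is the truth value of $\varphi(\vec\xi)$ in $L_\theta$.

Thus $p$ satisfies all instances of (a), (b) and (c) with $\vec\xi<\theta$. Each such instance is $(2\xi+5)$-invariant for some $\xi<\theta$, and hence is $\theta$-invariant. Let $q_0$ be obtained from $p$ by changing the root tag from $\theta$ to $\infty$. Then $q_0\equiv_\theta p$, and so $q_0$ satisfies the same instances. All other tags of $p$ are below $\theta$, and so $q_0\in N$. Finally, the instances of (a) and (b) are uniformly $\Delta_1$, by lemma~\ref{L.retag}. If one of them failed for some ordinals $\vec\xi$, then by $\Sigma_1$-elementarity one would fail with $\vec\xi\in N$, which we have ruled out.
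\end{proof}

Fix $e$, $n$ and $q_0$ as in the lemma. Call an ordinal $\gamma>\omega$ \emph{truthful} if for all $\varphi$ and all $\vec\xi<\gamma$, the verdict $\|\varphi^n(\vec\xi)\|_{q_0}$ is the truth value of $\varphi(\vec\xi)$ in $L_\gamma$. This is a $\Delta_1$ property with parameters in $N$, and $\theta$ has it. The next lemma shows that the verdicts amount to a truth predicate for all of $L$.

\begin{sublemma}\label{L.truthful}
The truthful ordinals are admissible and form a closed unbounded class, and $L_\gamma\prec L_\delta$ whenever $\gamma<\delta$ are truthful.
\end{sublemma}

\begin{proof}
If $\gamma$ is truthful, then $L_\gamma$ satisfies the same sentences as $L_\theta$, and so it is admissible. Each of its elements is therefore the $\xi$th element of the canonical well-order of $L$ for some $\xi<\gamma$, by a definition that is absolute between admissible levels. If $\gamma<\delta$ are truthful, then $L_\gamma$ and $L_\delta$ agree on formulas with ordinal parameters below $\gamma$, and it follows that $L_\gamma\prec L_\delta$. Closure is now a consequence of the elementary chain theorem.

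For each $\xi<\theta$, the $\Sigma_1$ assertion that there is a truthful ordinal above $\xi$ is witnessed by $\theta$, and so it holds in $N$. Thus $N$ satisfies the $\Pi_2$ assertion that the truthful ordinals are unbounded, and hence so does $V$.
\end{proof}

Let $P$ be the set of pairs $(\pi,m)$ such that $\pi$ is a template below $\theta$ and $\Pt_\theta(\pi,m)$ holds. Define
$$C=\{\gamma\geq\theta\mid \gamma\text{ is round and truthful, and }\Pt_\gamma(\pi,m)\text{ for all }(\pi,m)\in P\}.$$
This class is $\Delta_1$ in parameters, and it is closed by lemmas~\ref{L.pointer}(2) and~\ref{L.truthful}. To see that it is unbounded, let $\gamma$ be the height of any transitive $N'\prec_{\Sigma_2}V$ with $N\in N'$. Then $\gamma$ is round. It is a limit of truthful ordinals by elementarity, and so it is truthful. And $\Pt_\gamma(\pi,m)$ holds for all $(\pi,m)\in P$, by lemma~\ref{L.pointer}(3). So $\gamma\in C$.

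We now have everything but statement (2). The key step is that a variable ranging over $C$ can be replaced by a single constant.

\begin{sublemma}\label{L.eliminate}
Suppose that $q\in N$ extends $q_0$ and settles $\psi(\vec u,w)$. Then there are $m\in\omega$ and an extension $q'\in N$ of $q$ such that $q'$ settles $\psi(\vec u,c_m)$ and
$$\|\psi(\vec\xi,\gamma)\|_q=\|\psi(\vec\xi,c_m)\|_{q'}\qquad\text{whenever }\vec\xi<\gamma\in C.$$
\end{sublemma}

\begin{proof}
By lemma~\ref{L.independent}(a), applied to the ordinal $\theta$ itself, there are $r\leq q$ and $m$ with $r\forces m\approx\theta$. This property is $(\theta+3)$-invariant, and so we may replace all tags of $r$ that are at least $\theta+\omega3$ by $\infty$. The result still extends $q$, whose ordinal tags are below $\theta$. Thus we may assume that $r=\pi[\theta]$, for a template $\pi\supseteq q$ below $\theta$. By lemma~\ref{L.pointer}(1), we have $(\pi,m)\in P$. Let $q'=\pi[\infty]$, which is an extension of $q$ in $N$.

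Suppose that $\vec\xi<\gamma\in C$ and that $q'$ allows verdict $v$ for $\psi(\vec\xi,c_m)$. This property of $q'$ is $\gamma$-invariant, and so by~\eqref{E.template} the condition $\pi[\gamma]$ also allows $v$ for $\psi(\vec\xi,c_m)$. Let $r'\leq\pi[\gamma]$ witness this. Since $\gamma\in C$, lemma~\ref{L.pointer}(1) gives $\pi[\gamma]\forces m\approx\gamma$, and hence $r'\forces m\approx\gamma$. As $r'\leq q$, it therefore also witnesses that $q$ allows $v$ for $\psi(\vec\xi,\gamma)$. So $v=\|\psi(\vec\xi,\gamma)\|_q$.

Since $C$ is unbounded, this shows for every $\vec\xi$ that $q'$ allows at most one verdict for $\psi(\vec\xi,c_m)$. It allows at least one by lemma~\ref{L.independent}(a), and the displayed equation follows.
\end{proof}

We finish as one does when obtaining indiscernibles from a normal measure, by removing one variable at a time. Given a formula $\varphi(\vec u,w_1,\ldots,w_l)$, begin with $q_0$ and $\varphi^n$, and apply lemma~\ref{L.eliminate} to $w_l$, then to $w_{l-1}$, and so on. (The assertion that a condition in $N$ and a formula as required exist after $j$ steps is $\Sigma_2$, and so this induction is available in $T$.) We arrive at a condition $q$ and a formula $\psi(\vec u)$ such that
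$$\|\varphi^n(\vec\xi,\gamma_1,\ldots,\gamma_l)\|_{q_0}=\|\psi(\vec\xi)\|_q$$
whenever $\vec\xi<\gamma_1<\cdots<\gamma_l$ and all $\gamma_i\in C$. The right side does not depend on the $\gamma_i$. The left side is the truth value of $\varphi(\vec\xi,\gamma_1,\ldots,\gamma_l)$ in $L_\delta$, for any $\delta\in C$ above $\gamma_l$, because $\delta$ is truthful. This proves statement (2).
\end{proof}

\section{Analytic determinacy is equivalent over $\CA3$ to $\zs$}

It remains to check that the standard arguments concerning indiscernibles stay within our theory.

\begin{theorem}\label{T.sharp}
In $\CA3$, if there is an $L$-oracle, then $\zs$ exists.
\end{theorem}

\begin{proof}
The hypothesis and the conclusion are both $\Sigma^1_3$, and so the implication can be written as a $\Pi^1_4$ sentence. By theorem~\ref{T.conservation}, we may prove it in $T$. Let $C$ be as in theorem~\ref{T.indiscernibles}.

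We first verify that $L_\gamma\models\ZFC$ for $\gamma\in C$. Choose $\gamma<\gamma'<\gamma''<\delta$ in $C$. An instance of separation or collection with parameters in $L_\gamma$ is witnessed in $L_\delta$ by a definable subset of $L_\gamma$ or by $L_\gamma$ itself, and so it holds in $L_\gamma$ by elementarity. Next, we claim that $\gamma$ is a cardinal in $L_\delta$. Otherwise some $\xi<\gamma$ maps onto $\gamma$ there, and by indiscernibility over $\xi$, it also maps onto $\gamma''$. Let $f$ be the $<_L$-least surjection from $\xi$ onto $\gamma''$ in $L_\delta$, and choose $\eta<\xi$ with $f(\eta)=\gamma$. The pairs $(\gamma,\gamma'')$ and $(\gamma',\gamma'')$ are indiscernible over $\xi$ and $\eta$, and so also $f(\eta)=\gamma'$, a contradiction. By elementarity, $L_\gamma$ therefore has no largest cardinal, and G\"odel's condensation argument gives the power set axiom in $L_\gamma$.

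Let $\Sigma$ consist of the sentences $\varphi(d_0,\ldots,d_{k-1})$ such that $L_\delta\models\varphi(\gamma_0,\ldots,\gamma_{k-1})$ for some, equivalently all, $\gamma_0<\cdots<\gamma_{k-1}<\delta$ in $C$. This definition is $\Delta_1$, and so $\Sigma$ exists. It is a complete consistent extension of $\ZFC+V{=}L$ in which the $d_i$ are increasing indiscernible ordinals. It is unbounded, since $L_{\gamma_k}\prec L_\delta$ is closed under the Skolem terms. It is remarkable: if $t(\gamma_0,\ldots,\gamma_{j+k})=\xi<\gamma_j$, then we may apply theorem~\ref{T.indiscernibles}(2) with the parameters $\xi,\gamma_0,\ldots,\gamma_{j-1}$ to move the remaining arguments upward.

Finally, let $\alpha$ be any ordinal. Since $C$ is $\Delta_1$ and unbounded, the sequence of its first $\alpha$ elements exists by $\Sigma_1$ recursion. Choose $\delta\in C$ above them. Their Skolem hull in $L_\delta$ is the model generated from $\Sigma$ by indiscernibles of order type $\alpha$, and it is well-founded. Every countable well-order is isomorphic to an ordinal, and so $\Sigma$ witnesses that $\zs$ exists.
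\end{proof}

For completeness we include Martin's argument, in a form that uses only countable models.

\begin{theorem}[Martin]\label{T.Martin}
In $\CA1$, if $\zs$ exists, then $\Sigma^1_1$-determinacy holds.
\end{theorem}

\begin{proof}
Suppose that player I has the $\Pi^1_1$ winning condition; the other case is the same. By the Kleene--Brouwer normal form, we may computably assign to each position $s$ of $k$ complete rounds a linear order $<_s$ on $k$, increasing with $s$, so that he wins a play $z$ exactly when the union $<_z$ of these orders is a well-order. In the auxiliary game for an ordinal $\kappa$, player I must also name an ordinal below $\kappa$ after each round, and he loses if ever these ordinals fail to be ordered according to $<_s$. Otherwise he wins.

For a countable limit ordinal $\alpha$, let $M_\alpha$ be the transitive model generated from $\zs$ by $\alpha$ indiscernibles, and let $\kappa$ be one of them. The auxiliary game is closed, and so it is determined in $M_\alpha$. Let $\sigma_\kappa$ be the $<_L$-least winning strategy there. The player to whom it belongs is recorded in $\zs$, and so does not depend on $\alpha$ or $\kappa$. If it is player I, then he wins the original game by following $\sigma_\kappa$ and keeping the ordinals to himself.

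Suppose that it is player II. At a position where the named ordinals are correctly ordered indiscernibles below $\kappa$, the integer played by $\sigma_\kappa$ is recorded in $\zs$ and depends only on the earlier integer moves. This defines a strategy for her in the original game. If she lost a play $z$ by following it, then we could choose $\alpha$ and $\kappa$ so that $<_z$ embeds into the indiscernibles of $M_\alpha$ below $\kappa$. This would give an infinite branch through the tree of auxiliary positions that follow $\sigma_\kappa$ and are not yet lost for player I. But that tree has an ordinal ranking in the transitive model $M_\alpha$, a contradiction.
\end{proof}

\begin{proof}[Proof of the main theorem]
Statement (1) implies (2) by Martin's cone argument~\cite{Martin68}: if a Turing-invariant set is used as the payoff, then the cone above a winning strategy lies in the winner's set. Statement (1) implies (3), since the truth-telling game for $L$ is $\Sigma^1_1$. Each of (2) and (3) implies (4) by theorems~\ref{T.oracle} and~\ref{T.sharp}, and (4) implies (1) by theorem~\ref{T.Martin}.
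\end{proof}

\section{Questions}

We have not determined the weakest base theory for Harrington's theorem. Is it provable in $\CA2$, or in $\CA1$? Theorem~\ref{T.sharp}, at least, cannot be proved in $\ATR$. To see this, use the Gandy basis theorem to find the diagram $\tau$ of an $\omega$-model of $\KP$ with $\omega_1^\tau=\omega_1^{\mathrm{CK}}$, and use it repeatedly to place $\tau$ in a $\beta$-model all of whose ordinals are computable. That model satisfies $\ATR$ and regards $\tau$ as an $L$-oracle, but it has no well-founded model of $\ZFC$. Does full $\Sigma^1_1$-determinacy nevertheless imply the existence of $\zs$ over $\ATR$? Do determinacy and Turing determinacy come apart there?

There is a related question of computability. Our definition of $\zs$ from a winning strategy $\tau$ refers to a $\Sigma_2$-correct ordinal, which lies far above $\omega_1^\tau$. Is $\zs$ hyperarithmetic in every winning strategy for the truth-teller? Is it at least computable from finitely many hyperjumps of the strategy?

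\end{document}
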